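# Crystallization of the Gaussian core model at positive temperature in dimensions 8 and 24

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that classical particles in $\mathbb R^8$ or $\mathbb R^{24}$ with a Gaussian repulsion freeze into a crystal at low positive temperature. For each positive chemical potential and all sufficiently low temperatures, almost every sample from every translation-invariant Gibbs measure stays close to a single copy of the $E_8$ or Leech lattice on most of space. Translation and rotation symmetry are therefore spontaneously broken, and in 24 dimensions so is reflection symmetry. No restriction is placed on the defects that may occur.

The proof converts the sharp linear programming bound of Cohn, Kumar, Miller, Radchenko, and Viazovska into a nonnegative local energy density. It then applies a renormalization group built on random grids, which preserves Euclidean invariance exactly.

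## 1. Introduction

Does a perfect crystal survive being warmed? At any positive temperature it acquires a positive density of vacancies and dislocations, and it vibrates at every wavelength. In the plane these vibrations destroy periodicity. In higher dimensions order is expected to persist, and proving this is the positive-temperature half of the crystallization problem [BL, Si].

Cohn, Kumar, Miller, Radchenko, and Viazovska [CKMRV] settled the zero-temperature half in dimensions 8 and 24, by proving that $E_8$ and the Leech lattice are universally optimal. In this paper we settle the positive-temperature half in these dimensions for the Gaussian potential.

### 1.1. The Gaussian core model

Throughout, $d\in\{8,24\}$, and $\Lambda$ is $E_8$ or the Leech lattice, of density 1. Fix $\alpha,z_0>0$, and set
$$p(x)=e^{-\alpha|x|^2},\qquad \mu=\frac12\sum_{x\in\Lambda\setminus\{0\}}\Big(1+\frac{2\alpha|x|^2}{d}\Big)e^{-\alpha|x|^2}.$$
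A *Gibbs measure* at inverse temperature $\beta$ is a law for a locally finite set $X\subset\mathbb R^d$ with the following property. For each bounded Borel set $\Omega$, the conditional law of $Y=X\cap\Omega$ given $X\setminus\Omega$ has density proportional to
$$\exp\Big(\beta\mu|Y|-\beta\sum_{\{x,x'\}\subset X,\ \{x,x'\}\cap Y\neq\emptyset}p(x-x')\Big)$$
with respect to the Poisson process of intensity $z_0$. This is Stillinger's Gaussian core model [St]. Translation-invariant Gibbs measures exist for every $\beta$, and the Gibbs measure is unique when $\beta$ is small [Ru1, De].

The formula for $\mu$ merely fixes the unit of length. It is continuous in $\alpha$ and takes every positive value, so by rescaling we cover the potential $e^{-|x|^2}$ at every positive chemical potential.

**Definition 1.1.** We say $X$ *$\delta$-matches* a set $\Lambda_0$ at $z$ if there is a bijection, moving each point by at most $\delta$, between a subset of $X$ containing $X\cap B(z,20)$ and a subset of $\Lambda_0$ containing $\Lambda_0\cap B(z,20)$.

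**Theorem 1.2.** *Let $\delta>0$. For every sufficiently large $\beta$ there is a number $a$ with $|a-1|<\delta$ such that the following holds for every translation-invariant Gibbs measure. Almost surely, there is an isometric copy $\Lambda_X$ of $a\Lambda$ such that the set of $z\in\mathbb R^d$ at which $X$ $\delta$-matches $\Lambda_X$ has density at least $1-\delta$.*

The point is that one rigid lattice works throughout space.

**Corollary 1.3.** *For all sufficiently large $\beta$:*

1. *There are uncountably many ergodic translation-invariant Gibbs measures, and none is invariant under all rotations.*
2. *No extremal Gibbs measure is translation invariant.*
3. *When $d=24$, there are two mutually singular Gibbs measures that are invariant under all orientation-preserving isometries and are exchanged by a reflection.*

In particular, the model has a phase transition.

### 1.2. Earlier work

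Crystalline ground states are known for special potentials in the plane [Th], and with an added three-body term in $\mathbb R^3$ [FT]. Universal optimality was proved in [CKMRV] for $d=8,24$, and for the hexagonal lattice in the recent preprint [O1]. Cohen, Cohn, and Viazovska [CCV] proved that the ground states for $d=8,24$ are unique among isometry-invariant point processes.

At positive temperature, translation symmetry cannot be broken in the plane [FP, Ri]. Long-range order has been proved in models that restrict the defects, or that build in a reference lattice or an elasticity theory [HMR, BCHMR, GT]. Phase transitions in the continuum are known for various specially designed interactions [Ru2, LMP, HJLP, DR, O2], and for hard disks in the hyperbolic plane [BMP], but those results do not produce a crystal. We are not aware of a published proof of translation symmetry breaking at positive temperature for a rapidly decaying radial pair potential in any dimension.

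### 1.3. Proof techniques

We describe the configuration at a sequence of growing length scales. At each scale we choose a random grid and record at each grid point a noisy estimate of the nearby lattice. We show by induction that these records are distributed like noisy observations of a Gaussian elastic medium, up to corrections that shrink from one scale to the next.

The framework of block spins, large-field regions, and polymer expansions comes from [GK, Ba, BY]. It was applied to elasticity without defects in [ABKM]. Our blockwise integration is in the spirit of [OP], and random lattices were proposed as a way to retain rotation invariance in [CFL]. Three further features make the argument work for particles.

First, because the grids are random, the effective interaction is exactly Euclidean invariant. Only the lattice constant and two elastic moduli need to be renormalized.

Second, each step is a sequence of local moves that change a local free energy density. This density is bounded below, so near a large defect we can simply stop moving. We never have to classify dislocations or grain boundaries.

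Third, small defects are treated as soft inclusions in the elastic medium, which have almost no effect at the next scale.

### 1.4. Organization of the paper

Section 2 contains everything we need from [CKMRV]. Section 3 develops the Gaussian theory. Section 4 states the inductive hypothesis, and Section 5 carries out the inductive step. We deduce the main results in Section 6 and list open questions in Section 7.

## 2. A local form of the linear programming bound

Let $n_0=1$ for $d=8$ and $n_0=2$ for $d=24$. We use the following results from [CKMRV, §§4.4, 5.1, 6.1, 6.2]. There is a radial Schwartz function $f$ such that $\mu=\widehat f(0)-f(0)/2$, and such that each of $\widehat f$ and $\sigma:=p-f$, as a function of the radius, is a function $\Phi$ with these properties.

- $\Phi$ is even and holomorphic near $\mathbb R$. It is positive on $[0,\infty)$, except at the points $\sqrt{2n}$ with $n\ge n_0$.
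- For $\operatorname{Re}r^2>2n_0-2$,
$$\Phi(r)=4\sin^2(\pi r^2/2)\int_0^\infty \mathcal K(t)e^{-\pi r^2t}\,dt,$$
where $\mathcal K>0$ and the integral converges absolutely.
- Near $t=0$, the kernel $\mathcal K$ has a convergent expansion in terms $t^je^{-\pi m/t}$ with $m\ge1$, with finitely many $j$ for each $m$.

In particular, the real zeros of $\Phi$ are exactly double.

**Lemma 2.1.** *We have $\widehat f=\widehat\psi^{\,2}$ for a real radial function $\psi$. The functions $\psi$ and $\sigma$, and all their derivatives, decay exponentially.*

*Proof.* We have $\mathcal K(t)\sim ct^je^{-\pi m/t}$ as $t\to0$, for some $c>0$, $j$, and $m\ge1$. For real $r=x\to\infty$, the integral is therefore $O(e^{-6x})$ and is concentrated where $t=(1+o(1))\sqrt m/x$. Replacing $x$ by $x+iy$ with $|y|\le1$ multiplies it by $e^{-2\pi i\sqrt m\,y}+o(1)$.

Hence in a thin enough strip about $\mathbb R$, the only zeros of $\Phi$ are its real double zeros. In that strip $\Phi$ has an even holomorphic square root, which is real on $\mathbb R$ and is $O(e^{-|x|})$. Cauchy's estimates give the claim for $\sigma$. For $\widehat f$, the square root extends holomorphically to a tube about $\mathbb R^d$, and shifting the contour in the inverse Fourier transform gives the claim for $\psi$. ∎

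Fix a smooth radial bump $\theta_0\ge 0$ of integral 1 that is positive on $B(0,20)$, and define
$$\mathcal E(z)=\frac12\Big(\sum_{x\in X}\psi(z-x)-\widehat\psi(0)\Big)^2+\frac12\sum_{x\ne x'}\theta_0(z-x)\,\sigma(x-x')\ \ge0 .$$
For a configuration on a torus, lifted periodically, expanding the square gives
$$\int\mathcal E=\text{(potential energy)}-\mu|X|+\text{const}.\tag{2.1}$$
By Poisson summation, $\mathcal E$ vanishes identically on every isometric copy of $\Lambda$.

Let $Q^0(z;u)$ be the quadratic term of $\mathcal E(z)$ when the sites $q\in\Lambda$ are displaced by $u_q$. It is a sum of squares of linear functionals that have exponentially decaying coefficients and vanish on infinitesimal rigid motions. Because the zeros of $\sigma$ are exactly double, it dominates the squared first-order change of every distance between sites near $z$.

Let $\mathcal E^R$ be defined like $\mathcal E$, with $\psi$ and $\sigma$ cut off outside $B(0,R)$. Let $\delta(z)$ be the infimum of the $\delta$ for which $X$ $\delta$-matches some isometric copy of $\Lambda$ at $z$.

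**Lemma 2.2.** *There is a $c>0$ such that for all large $R$, all $X$, and all $z$,*
$$\int_{B(z,3R)}\mathcal E^R\ge c\min(\delta(z)^2,1).$$

*Proof.* Take $z=0$, and consider a sequence of configurations along which $R\to\infty$ and the integral tends to 0. Since $\sigma(0)>0$, they are uniformly separated in $B(0,2R)$. A subsequence therefore converges locally to a set $X$ with $\mathcal E\equiv0$.

All squared distances in $X$ are even integers that are at least $2n_0$. As in [CE, Lemma 8.2] and [CCV], $X$ lies in a translate of an even lattice $\Lambda'$. Since $\widehat\psi(0)\ne0$, we have $\sum_{x\in X}\chi(z-x)=\widehat\chi(0)$ for every Schwartz function $\chi$ whose Fourier transform is supported close to 0. Thus $X$ has density 1, and $\Lambda'$ is unimodular. The same identity then holds for the translate of $\Lambda'$, and taking $\chi>0$ shows that $X$ is the whole translate. Hence $\Lambda'$ has minimal norm $2n_0$ and is isometric to $\Lambda$ [CS].

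So when the integral is small, the configuration is close to a copy of $\Lambda$ on $B(0,30)$. The terms involving $\sigma$ then control the squared errors in all mutual distances, and these determine the points up to an isometry, with linear error. ∎

## 3. Gaussian elasticity

### 3.1. Scales

Let $L_0=1$ and $L_{n+1}=M_nL_n$, and set
$$\beta_n=\beta L_n^{d-2},\quad t_n=\beta_n^{-1/2},\quad \lambda_n=\log\beta_n,\quad \varepsilon_n=\beta_n^{-1/(10d)}.$$
For $n\ge1$ let $M_n=\lambda_n^A$ and $E_n=\lambda_n^B$, while $M_0=\lambda_0^{3dA}$ and $E_0=\lambda_0^{2B}$. Finally, let $G_n=E_n/\lambda_n^{B_0}$ and $\Gamma_n=\lambda_n^{2B}$. We choose $B_0$, $A$, $B$, and $\beta$ large, in that order. Then $\lambda_n\ge\lambda_0+n$, the ratio $\lambda_{n+1}/\lambda_n$ is close to 1, $\varepsilon_{n+1}\ge\varepsilon_nM_n^{-1/10}$, and $L_n\ge M_n^{2d}$ for $n\ge1$.

We usually omit the index $n$, and we use three classes of quantities.

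- In $\lambda^{O(1)}$ and $M^{O(1)}$, the exponent depends only on $d$.
- A quantity is *polylogarithmic* if it is at most a power of $\lambda$, where the power may depend on $A$ and $B$.
- A quantity is *negligible* if it is at most $\beta_n^{-2/5}$ times a polylogarithmic quantity.

Bounds on densities refer to the integral of the absolute value over any unit ball. In *level-$n$ units*, positions are measured in units of $L_n$ and displacements in units of $t_n$. We write $S^{+r}$ for the closed $r$-neighborhood of $S$.

Each level has four lengths $b\ll R\ll W\ll\ell$, all equal to $\lambda^{O(1)}$ in its own units. We set $b=2\lceil\lambda\rceil$ and $\ell=10W$, and we choose $R$ and $W$ below.

### 3.2. Random grids

**Lemma 3.1.** *There is a random set $\mathcal P$, with points colored $1,\dots,C$ where $C=\lambda^{O(1)}$, that is obtained from a Poisson process by an isometry-equivariant rule of range $\lambda^{O(1)}$ and has the following properties. Its points are 1-separated, and points of the same color are more than $10R$ apart. A given unit cube contains a hole, meaning a point at distance more than $b$ from $\mathcal P$, with probability at most $\exp(-e^{\lambda/2})$.*

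*Proof.* For each binary label of length $b/2$, take an independent Poisson process of intensity $R^{-d}$. Delete every point that has another point with the same label within distance $10R$. A given unit ball is left empty with probability at most $\exp(-c2^{b/2}R^{-d})$.

We now use the ruling-set algorithm of [AGLP]. To *prune at distance $r\le10R$*, go through the bits in order, and at each stage delete the points with bit 1 that are within $r$ of a remaining point with bit 0. The survivors are more than $r$ apart, and every point is within $br/2$ of a survivor.

Let $\mathcal P$ be the result of pruning at distance 1. Give color 1 to the survivors of pruning $\mathcal P$ at distance $10R$, remove them, and repeat. Each round colors a point within $5bR$ of every uncolored point, so $(bR)^{O(1)}$ rounds suffice. ∎

Holes have finite range of dependence. Therefore, for any $k$ unit cubes, Hölder's inequality gives
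$$\mathbb E\exp\big(\lambda^{6B}\cdot\#\{\text{cubes containing a hole}\}\big)\le e^{k/\beta_n},\tag{3.1}$$
and by the Lovász local lemma none of them contains a hole with probability at least $e^{-k}$.

### 3.3. The linear problem

We work in the units of some level, with a lattice constant $a$ close to 1. A *mark* is an isometric copy of $a\Lambda$. The marks form a compact manifold, which we equip with its invariant probability measure.

Fix a mark $\Lambda_0$. Nearby marks have the form $\exp(t\xi)\Lambda_0$, where the *coordinate* $\xi$ is an infinitesimal rigid motion. Let $\theta$ be a smooth radial bump of integral 1 supported in the unit ball, let $\theta_s(z)=s^{-d}\theta(z/s)$, and set
$$\|\xi\|_{x,s}^2=\int\theta_s(z-x)|\xi(z)|^2\,dz.$$
We call $\Lambda_0$ a *chart* for some marks if their coordinates have size at most $\beta_n^{1/100}$. It is a chart for the particles in a region if they correspond bijectively to the sites there, with displacements of at most that size.

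Let $\varphi$ be the convolution of a small radial bump with two copies of the normalized indicator function of the Voronoi cell. For $u\colon\Lambda_0\to\mathbb R^d$, let $Iu(z)$ be the average of the $u_q$ with weights $\varphi(z-q)$. This interpolation reproduces affine maps. Let $Su$ be the symmetrized gradient of $Iu$, and let $A_{x,s}u$ be the orthogonal projection of $Iu$ onto the infinitesimal rigid motions in the norm $\|\cdot\|_{x,s}$. Our elastic energy density is
$$Q(z;u)=Q^0(z;u)+c_1|Su(z)|^2+c_2(\operatorname{tr}Su(z))^2.$$
Here $Q^0$ is transported to $\Lambda_0$ by scaling, multiplied by $\beta$, and written in the present units. The moduli $c_1,c_2$ will be so small that $Q^0/2\le Q\le2Q^0$.

*Data* in a ball consist of:

- observations $(x_i,s_i,y_i)$, where $s_i\in\{1,1/M\}$ and $y_i$ is an infinitesimal rigid motion;
- a stiffness function $\kappa\le1$;
- only when $L=M=M_0$, prescribed values of $u$ at some sites.

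The *energy* is
$$\int\kappa\,Q(z;u)\,dz+\frac12\sum_i s_i^{d-2}\|y_i-A_{x_i,s_i}u\|_{x_i,s_i}^2+\frac12L^{-d}\sum_{q\notin\text{ball}}\|A_{q,1}u\|_{q,1}^2 .$$
The last sum only serves to hold the lattice in place far away. Spreading each observation term with $\theta_{s_i}$ gives an *energy density*. Let $m$ be the minimizer.

Let $H$ be the Hessian in the unprescribed variables when $\kappa\equiv1$. Let $H_0$ be the translation-invariant Hessian obtained when the ball is empty. The *free energy density* is
$$e(x)=\text{(energy density of $m$)}+\sum_iJ_i\,\theta_{s_i}(x-x_i)+\frac12\sum_q\varphi(x-q)\operatorname{tr}(\log H-\log H_0)_{qq}.$$
Here $J_i=O(\lambda)$ normalizes the $i$-th Gaussian observation with respect to the invariant measure on marks. We normalize Hessians so that $(\det H)^{-1/2}$ is the Gaussian integral against $z_0$ times Lebesgue measure on physical positions, and we set $(\log H)_{qq}=0$ at prescribed sites.

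We call the data *pinned* if the following conditions hold.

- Observations of scale $s$ are $s$-separated.
- The stiffness is at least $M^{-1/4}$ and is Lipschitz at scale $1/M$. The set where $\kappa<1$ has volume at most $M^{1-d}$ in each unit ball.
- Every point is within $b$ of an observation of scale 1, or at least half of each unit ball is within $b/M$ of an observation of scale $1/M$, or all sites are prescribed.

Pinned data define a Gaussian law for $u$, and hence a *predictive law* for any further observations or site values. The *innovation* of such further data is the resulting increase in the minimal energy. It is half their squared distance from the predicted mean, in the metric of the predicted covariance.

**Lemma 3.2.** *Consider pinned data of size at most $Y\le\beta_n^{1/50}$.*

1. *The quadratic part of the energy is at least $\lambda^{-O(1)}\|u\|_2^2$. For two observations of scale 1 within distance $4b$, and any $u$, the energy of $u$ within $10b$ of them is at least $\lambda^{-O(1)}\|y_i-y_j\|^2$.*
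2. *Changing the data outside $B(x,r)$ changes $e$ and the predictive laws near $x$ by at most $M^{O(1)}(1+Y^2)\exp(-r/\lambda^{O(1)})$.*
3. *The last two terms of $e$ are bounded by $M^{O(1)}$. If all the data are observations of scale 1, they are bounded by $\lambda^{O(1)}$, as are their derivatives in $c_1,c_2$.*
4. *Adding data near a point increases $\int e$ by minus the logarithm of their predictive density. This is exact if $\kappa\equiv1$, and it holds up to $M^{O(1)}$ in general. The quadratic part of the old energy, evaluated on the change in $m$, plus the new observation terms, equals the innovation.*
5. *Suppose all the data are observations of scale 1. If $\kappa\equiv1$, then the difference quotients of $m$ of any fixed order are at most $\lambda^{O(1)}Y$, and those of the kernel of $H^{-1}-H_0^{-1}$ are at most $\lambda^{O(1)}$. Replacing $\kappa\equiv1$ by an admissible stiffness changes $e$ by at most $\lambda^{O(1)}Y^2/M$.*
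6. *If the data are the coordinates of marks or particles, then changing the chart changes $e$ and the predictive laws negligibly, away from the boundary of the ball.*

*Proof.* (1) Interpolate $u$ affinely on a periodic triangulation. The symmetrized gradient on a simplex is bounded by the changes in its edge lengths, and hence by $\sqrt Q$. The Korn and Sobolev inequalities bound the $L^2$ distance from $u$ to a rigid motion on a ball by the $L^{2d/(d+2)}$ norm of this gradient. By Hölder's inequality, the set where $\kappa<1$ enters with the factor $(M^{1-d})^{2/d}M^{1/4}<1$, so it does no harm. The observations or prescribed sites then control the rigid motion. The same estimate compares $A_{x_i,1}u$ with $A_{x_j,1}u$.

(2) We use the Combes–Thomas argument [CT]. Let $\omega$ have small slope $\epsilon$. Commuting $e^{\pm\omega}$ through the linear functionals that make up the energy produces errors whose squares sum to $O(\epsilon^2\|u\|_2^2)$. By (1), the Hessian conjugated by $e^\omega$ still dominates half of the original form when $\epsilon=\lambda^{-O(1)}$. Thus the inverse Hessian and the resolvents $(H+s)^{-1}$, $s\ge0$, decay exponentially on the scale $1/\epsilon$. This handles $m$ and the predictive laws. For the logarithm, use
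$$\log H-\log H'=\int_0^\infty(H'+s)^{-1}(H-H')(H+s)^{-1}\,ds.\tag{3.2}$$

(3) Without prescribed sites, $H-H_0$ is a sum of pieces supported in unit balls. Their trace norms are $M^{O(1)}$ times the spectral gap, or $\lambda^{O(1)}$ times the gap if all scales are 1. Now apply (3.2) and the decay from (2). Differentiating in $c_i$ inserts a form bounded by a constant times $H$. When there are prescribed sites, a unit ball contains only $M^{O(1)}$ sites, and the bound is immediate.

(4) Complete the square. The sum over $q$ of the change in $\operatorname{tr}(\log H)_{qq}$ is the logarithm of a ratio of determinants. If $\kappa\not\equiv1$, we have used the wrong covariance in this ratio, and both versions of its logarithm are $M^{O(1)}$.

(5) The function $H_0m$ is a combination of translates of functions that are smooth at scale 1. The operator $H_0^{-1}$ commutes with lattice translations and is bounded on exponentially weighted $\ell^2$ spaces. All difference quotients of $m$ are therefore bounded in local $\ell^2$, and hence uniformly. The same argument applies in each variable to $H^{-1}-H_0^{-1}=H^{-1}(H_0-H)H_0^{-1}$.

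Softening changes $m$ by a function whose energy is at most $\int_{\kappa<1}Q(z;m)/\kappa$, with exponential weights if we localize. This is at most $\lambda^{O(1)}Y^2M^{5/4-d}$, and the Cauchy–Schwarz inequality gives the last claim.

(6) Identify the two lattices by the small motion between them. The form $Q$ is unchanged, and the other coefficients change by relative amounts $tYM^{O(1)}$. Up to errors $tY^2M^{O(1)}$, the data change by subtraction of a common infinitesimal rigid motion. That changes $m$ by the same motion and leaves $e$ unchanged, apart from boundary effects controlled by (2). ∎

Choose $R\ge\lambda^2+100b$, with $R=\lambda^{O(1)}$, so that the error in (2) is negligible for $r=R/4$. Choose $W=\lambda^{O(1)}$ at least $1000R(C+1)$ and at least 100 times the range of the grid.

From now on, $e(x)$ is computed from the data in $B(x,R)$ alone. The chart is the nearest mark, or the lattice that best fits the nearest particles. This makes $e(x)$ an equivariant function of finite range. By (2) and (6), on any ball where a single chart is available, it differs negligibly from the density of a single linear problem. We use this fact without further comment.

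## 4. Polymer representations

We work on a cubic torus, whose side is large in terms of the level $n$.

A configuration $y$ of level 0 is a finite set of particles. Its reference measure is the unnormalized Poisson measure of intensity $z_0$, and its weight is $\rho_0=\exp(-\beta\int\mathcal E)$. At this level $e$ denotes $\beta\mathcal E^R$, we take $a=1$ and $c_1=c_2=0$, and a point $z$ is *bad* if $\delta(z)>t\sqrt E$.

A configuration of level $n\ge1$ is a grid with a mark at each point. The reference measure is the law of the grid times the invariant measure on the marks. We regard the marks as observations of scale 1. The *mismatch* of two marks within distance $4b$ is the squared norm of the coordinate of one relative to the other, and it is infinite if neither is a chart for the other. A point $x$ is *bad* if it is a hole, or if two marks in $B(x,2b)$ have mismatch greater than $E$.

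Write $\mathcal B$ for the set of bad points and $\mathcal H$ for the set of holes. By chaining neighbors, a ball of polylogarithmic radius without bad points has a chart in which all coordinates are polylogarithmic.

A *polymer* is a compact connected set $S$, and $|S|$ is the least number of balls of radius $\ell$ needed to cover it. For a signed measure $K$ on polymers, let
$$\|K\|_c=\sup_x\int \mathbf 1\{S\cap B(x,\ell)\neq\emptyset\}\,e^{c|S|}\,d|K|(S).$$

**Proposition 4.1.** *There are lattice constants $a_n$, moduli $c_{1,n},c_{2,n}$, and equivariant Markov kernels of finite range from level $n$ to level $n+1$, such that the image of the weight $\rho_0$ at level $n$ has density*
$$\rho_n(y)=\mathrm{const}\cdot e^{-\int h}\;\Xi,\qquad \Xi=\sum_{k\ge0}\frac1{k!}\int\mathbf 1\{S_1,\dots,S_k\text{ are disjoint and cover }\mathcal B\}\prod_iK(dS_i;y).$$
*Here*
$$h=r+\begin{cases}e&\text{outside }\mathcal B^{+W},\\ G&\text{on }\mathcal B^{+W}\setminus\mathcal H^{+W},\\ -\Gamma&\text{on }\mathcal H^{+W},\end{cases}$$
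*and the following conditions hold.*

**(H1)** *The function $r(x;y)$ depends only on $y$ in $B(x,\ell)$, and $K(dS;y)$ only on $y$ in $S^{+\ell}$. Apart from polymers of diameter comparable to the torus, they are given by isometry-equivariant rules that do not depend on the torus.*

**(H2)** $\|K\|_1\le\varepsilon^{3/2}$.

**(H3)** *We have $|r|\le\varepsilon E^2$ and $|\nabla_xr|\le1$, and $r=0$ at level 0. Suppose $B(x,2\ell)$ has no bad point, has chart $\Lambda_0$, and has largest mismatch $g$. Then*
$$|r(x;\Lambda_0)|\le\varepsilon M,\qquad |r(x;y)-r(x;\Lambda_0)|\le\varepsilon(1+g)^2,$$
*where $r(x;\Lambda_0)$ means that every mark is replaced by $\Lambda_0$.*

We will produce such representations by the following regrouping. Suppose we have a finite signed measure $\mathfrak m$ on a space of *objects*, each supported on a polymer. Suppose also that $\Phi$ is a symmetric $\{0,1\}$-valued function of tuples of objects, which is multiplicative over groups with disjoint supports. Grouping tuples into connected components gives
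$$\sum_k\frac1{k!}\int\Phi\,d\mathfrak m^{\otimes k}=\sum_k\frac1{k!}\int\mathbf 1\{S_i\text{ disjoint}\}\prod_iK(dS_i).\tag{4.1}$$
Here $K$ is the image, under taking the union of supports, of $\sum_{k\ge1}\frac1{k!}\Phi\,\mathfrak m^{\otimes k}$ restricted to tuples with connected union. The identity persists if we require on both sides that the union cover a given set. If $\mathfrak m$ and $\Phi$ are random, and the parts supported in disjoint sets are independent, then taking expectations replaces $K$ by $\mathbb EK$.

Divide the torus into cubes of side about $\ell$.

**Lemma 4.2.** *There is a constant $c=c(d)$ with the following property. If $\|\mathfrak m\|_c\le\epsilon\le1$, then the tuples with $k\geq1$ contribute $O(\epsilon)$ to $\|K\|_1$, and those with $k\ge2$ contribute $O(\epsilon^2)$. The same holds for $\mathbb EK$ if the weight of each tuple is multiplied by a factor of at most $Z(\mathcal A)$, where $\mathcal A$ is the set of cubes it meets and $\mathbb EZ(\mathcal A)\le e^{2|\mathcal A|}$.*

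*Proof.* A tuple meeting exactly the cubes in $\mathcal A$ has $\sum|S_i|\ge c'|\mathcal A|$, with $c'=c'(d)>0$. Multiply the weight of each object by $\epsilon^{-1}e^{c|S|}$, and sum over all tuples inside $\mathcal A$. This shows that those with at least $j$ members have total mass at most $\epsilon^je^{-cc'|\mathcal A|}e^{O(|\mathcal A|)}$. There are only $e^{O(N)}$ connected sets of $N$ cubes containing a given cube. ∎

*Proof of Proposition 4.1 for $n=0$.* The difference $\beta\int(\mathcal E-\mathcal E^R)$ is a constant plus a sum of terms $w(x-x')$ over pairs of particles, including $x=x'$. By Lemma 2.1, $|w(x)|\le\beta^{-3}e^{-c'|x|}$.

We take as objects the pairs, with weight $e^{-w}-1$ and supported on the segment between them, and the components $U$ of $\mathcal B^{+W}$, with weight $\exp(G\operatorname{vol}U-\beta\int_U\mathcal E^R)$. The function $\Phi$ requires that the objects be distinct and that each bad point in their supports lie in one of the chosen components. Then (4.1) gives the representation.

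Let $n_Q$ count the particles in the cubes $Q$ of a fine mesh. Apply Lemma 2.2 at a maximal $6R$-separated set of bad points, and use $\sigma(0)>0$. If $B_0$ is large, the weight of $U$ is then at most
$$\exp\Big(-G\operatorname{vol}U-\sum_{Q\subset U,\ n_Q\ge2}n_Q^2\Big).$$
Now follow the proof of Lemma 4.2 with $\epsilon=1/\beta$, summing over the pairs first. Cubes with $n_Q\ge2$ contribute an extra factor of at most $\exp(\sum n_Q^2)$. They are bad and hence lie in chosen components, which cancel that factor. Thus $\|K\|_1=O(1/\beta)$. ∎

## 5. The renormalization step

Assume Proposition 4.1 at level $n$. We call level $n$ *fine* and level $n+1$ *coarse*, and we put primes on coarse quantities. We use coarse units unless we say otherwise, so fine marks are observations of scale $1/M$. When $n=0$, the particles are prescribed sites instead. Set $\Theta=\lambda^{B/2}$, which exceeds every quantity $M^{O(1)}$ that occurs below.

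Coarse marks will be sampled with the fine lattice constant, and then dilated about their grid points to have the new one. The dilation is determined by the rule $r$ in Section 5.6, and it changes polylogarithmic mismatches by less than 1. The set $\mathcal B'$ refers to the dilated marks.

### 5.1. Small defects

Let $\eta=\eta(d)>0$ be small. The *defect volume* of a set is the volume of its intersection with the fine set $\mathcal B^{+W}$, in fine units. A point $x$ is *severe* if $B(x,10R)$ has defect volume greater than $M^\eta$, or if $n=0$ and this ball contains a bad point.

Let $\mathcal V$ be the set of points within fine distance $M^{2\eta}$ of $\mathcal B$. We discard the fine marks in $\mathcal V$, set $\kappa=M^{-1/4}$ on $\mathcal V$, and let $\kappa$ rise linearly to 1 over one fine unit. Let $e_0$ be the free energy density, in coarse units, of the retained fine data with this stiffness. An *island* is a component of the set of points within fine distance $M^{1/3}$ of $\mathcal B$.

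**Lemma 5.1.** *After subtracting a constant of size $M^{O(1)}$ from $e$ and $h$, the following holds at distance at least $8R$ from all severe points and fine holes. The retained data within distance $6R$ are pinned and have a chart with polylogarithmic coordinates. Outside the islands, $e-e_0$ is negligible. Each island $O$ has diameter less than 1, and*
$$\int_O(h-e_0)\ge G\cdot(\text{defect volume of }O)-M^{O(1)}.$$

*Proof.* The constant accounts for the change in $H_0$ between the levels, and it is bounded as in Lemma 3.2(3). If $n=0$, there are no islands in the region considered, and the claim is Taylor's formula for $\mathcal E$.

Let $n\ge1$, and use fine units. Locally, $\mathcal B^{+W}$ is covered by $M^\eta$ balls of radius $3W$. Merge any two balls whose $10\ell$-neighborhoods meet, and repeat. We obtain balls $B_i$ of radius at most $M^\eta\lambda^{O(1)}$, whose $10\ell$-neighborhoods are disjoint and lie in $\mathcal V$. Any two grid points outside these balls are joined by a short path with no bad points, which gives the chart. The volume and diameter bounds hold because $\eta$ is small.

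In fine units, the proof of Lemma 3.2(2) gives a decay length of at most $M^{1/4}$ for the softened problem. Hence $e-e_0$ is negligible outside the islands.

Fix an island $O$. Let $u$ minimize the energy with $\kappa\equiv1$ and with all the marks outside the $B_i$. Outside the sets $B_i^{+\ell}$, its energy density agrees with that in $e$, up to a negligible error. For each $B_i$ in $O$, interpolate across the shell $B_i^{+3\ell}\setminus B_i^{+2\ell}$ from $u$ to its best rigid approximation on that shell, and use the rigid motion inside. By Korn's inequality, the elastic energy of the result in $B_i^{+4\ell}$ is at most $M^{O(\eta)}\lambda^{O(1)}$ times that of $u$ in $B_i^{+4\ell}\setminus B_i^{+\ell}$, plus a negligible amount.

The factor $\kappa=M^{-1/4}$ outweighs this loss, and no marks are retained in $\mathcal V$. Thus the new field is a competitor for the problem softened in $O$, with energy at most that of $u$ outside these sets $B_i^{+\ell}$. The two minimizers differ negligibly outside $O$, so the inequality holds for the energies in $O$. The other terms of the densities contribute $M^{O(1)}$, and $h$ contains the term $G$ on $\mathcal B^{+W}$. ∎

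### 5.2. Passing between the levels

*From fine to coarse.* Sample an independent coarse grid $\{x_j\}$, and choose its marks in order of color. Suppose there is no severe point or hole within $R$ of $x_j$, and the retained fine data and earlier coarse marks in $B(x_j,R)$ have a chart. Then we draw the mark at $x_j$ from the Gaussian predictive law given those data and the stiffness $\kappa$. Otherwise we draw it from the invariant measure. Let $k_j$ be its density.

Here and below, Gaussian laws are conditioned to have coordinates of size at most $\beta_n^{1/50}$, which changes them negligibly. This defines the kernel in Proposition 4.1.

*From coarse to fine.* To compute $\rho'$, we fix the coarse configuration $y'$ and integrate over the fine one by importance sampling. The *cell* of $x_j$ is the union of the Voronoi cells of the points of its mark that lie in $B(x_j,2b)$, minus all cells of earlier color. The cells cover everything except holes. Where the coarse marks have a chart, a fixed neighborhood of each site lies in a single cell.

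Sample the fine grid, and then sample the fine data cell by cell in order of color. The *default law* is the invariant measure on marks, or the Poisson process if $n=0$. Call the cell of $x_j$ *regular* if there is no coarse hole in $B(x_j,R)$, and the coarse marks and earlier fine data in that ball have a chart.

In a regular cell we use the predictive law given those data, with $\kappa\equiv1$, except that with probability $e^{-\Theta}$ we use the default law. Everywhere else we use the default law. Let $q_j$ be the density in the $j$-th cell, so that
$$\log q_j\ge-\Theta-M^{O(1)}.$$
Given $y'$, the resulting fine configuration is a function of independent noise, with range at most $W/10$. Up to a constant factor,
$$\rho'(y')=\mathbb E\Big[e^{-\int h}\,\Xi\,\prod_j\frac{k_j}{q_j}\Big].\tag{5.1}$$
When $n=0$, the uncovered part of the holes contributes a further factor, exponential in its volume. It is absorbed in the terms $M^{O(1)}\operatorname{vol}U$ below.

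A *seed* is a regular cell whose sampled data have innovation greater than $\Theta/2$, or do not lie in the chart. Given everything sampled earlier, a cell is a seed with probability at most $e^{-\Theta/3}$.

### 5.3. Local moves

Starting from the retained fine data, add the coarse marks one color at a time. Then remove the fine data one color of cells at a time, in reverse order. Let $e_k$ be the free energy density after stage $k$, for $0\le k\le2C$, always with stiffness $\kappa$. Wherever it is defined,
$$e_k\ge-M^{O(1)}.\tag{5.2}$$
Let $\bar e$ be the density of the coarse marks alone with $\kappa\equiv1$. It depends only on $y'$.

A *move* $\tau$ is the addition of one coarse mark or the removal of one cell. If it occurs at $x_j$ in stage $k$, set
$$T_\tau=(e_k-e_{k-1})\mathbf 1_{B(x_j,2R)},\qquad \gamma_\tau=\begin{cases}-\log k_j&\text{for an addition,}\\ \log q_j&\text{for a removal.}\end{cases}$$
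Points of one color are $10R$ apart, so the $T_\tau$ of stage $k$ add up exactly to $e_k-e_{k-1}$. The product in (5.1) is $\exp(-\sum\gamma_\tau)$.

Let $\mathcal D$ consist of the severe points, the holes of both levels, and the points $x_j$ whose marks were drawn from a Gaussian law and have innovation greater than $\lambda^{3B}$. A move of stage $k$ is *legal* if it is at distance at least $20R(k+1)$ from $\mathcal D$. The moves whose supports contain a given point therefore become illegal from some stage on, if they do so at all.

**Lemma 5.2.** *For a legal move, $T_\tau$ is defined, and*
$$\gamma_\tau\ge\int T_\tau-\Theta-M^{O(1)}.$$
*If there is no fine bad point within $6R$, then $\gamma_\tau\ge\int T_\tau$ up to a negligible error. In that case equality holds, up to a negligible error, unless the move removes a seed.*

*Proof.* We first show by induction on the stage that the data near a legal move have a chart with polylogarithmic coordinates. Lemma 5.1 starts the induction. A legal addition increases the energy by at most $\lambda^{3B}$, and it acts within distance $2R$. The energy in a ball at stage $k$ is thus at most that in a ball larger by $4R$ at stage $k-1$, plus a polylogarithmic amount. It stays polylogarithmic, and Lemma 3.2(1) bounds the new coordinates. Removals need no further argument.

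Now apply Lemma 3.2(4). An addition uses exactly the predictive law. For a removal with no bad point nearby, $q_j$ is at least $1-e^{-\Theta}$ times the predictive density. If the cell is not a seed, the default law adds a relative amount of at most $e^{-\Theta/3}$. For any other legal removal, $\int T_\tau\le M^{O(1)}$ and $\log q_j\ge-\Theta-M^{O(1)}$. ∎

Define the *wild set* $\mathcal W$ to consist of $\mathcal B'$, the fine holes, and the grid points of the seeds.

**Lemma 5.3.** *At distance greater than $W/5$ from $\mathcal W$, every cell is regular, and there is no fine bad point and no point of $\mathcal D$.*

*Proof.* We show by induction on the color $c$ that cells at distance at least $10R(c+1)$ from $\mathcal W$ are regular. For the coarse marks alone, the minimizer has energy density at most $\lambda^{O(1)}E'$ pointwise, by Lemma 3.2(5). Each color then changes the minimizer near a given point through a single cell, whose innovation is at most $\Theta/2$.

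By Lemma 3.2(4), the energy in a ball of radius $\lambda^{O(1)}$ fine units therefore stays below
$$\lambda^{O(1)}\big(E'M^{-d}+\Theta\big),$$
and all coordinates stay below $M^{O(1)}\sqrt{E'}$. This continues the induction. Since $A$ and $B$ are large, it also shows that all fine mismatches are less than $E$, or that $\delta(z)<t\sqrt E$ if $n=0$. Finally, it shows that the innovations of additions are less than $\lambda^{3B}$. ∎

### 5.4. The weight of a wild region

Call a move *outer* if it is at distance at least $W/2$ from $\mathcal W$. By Lemmas 5.2 and 5.3, outer moves are legal and $\gamma_\tau-\int T_\tau$ is negligible for them. Outside $\mathcal W^{+W}$ the moves telescope, so $h+\sum T_\tau=\bar e+r$ there, up to a negligible error.

Let $\bar h$ equal $\bar e$ outside $\mathcal B'^{+W}$, equal $G'$ on $\mathcal B'^{+W}\setminus\mathcal H'^{+W}$, and equal $-\Gamma'$ on $\mathcal H'^{+W}$. Then we have the exact identity
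$$\int h+\sum_\tau\gamma_\tau=\int\bar h+\int d\mathfrak a+\sum_UY_U.\tag{5.3}$$
The measure $\mathfrak a$ lives outside $\mathcal W^{+W}$, where it is $r\,dx$ plus the negligible errors just mentioned. The sum is over the components $U$ of $\mathcal W^{+W}$, and
$$Y_U=\int_U\Big(h-\bar h+\sum_{\text{outer}}T_\tau\Big)+\sum_{\tau\text{ in }U}\gamma_\tau-\sum_{\text{outer }\tau\text{ in }U}\int T_\tau .$$
Let $n_H(U)$ be the number of fine unit cubes in $U$ that contain a fine hole.

**Lemma 5.4.** *We have*
$$Y_U\ge G'\operatorname{vol}(U\cap\mathcal B'^{+W})-M^{O(1)}\operatorname{vol}U-\lambda^{4B}n_H(U).$$

*Proof.* Apply Lemma 5.2 to all the legal moves in $U$ that are not outer. Their supports lie in $U$. Let $\mathcal Z$ be $\mathcal D^{+10R}$, adjusted slightly so that its boundary cuts no island.

No legal move reaches $\mathcal Z$, and there we use $h$ as it stands. Outside $\mathcal Z$,
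$$h+\sum_{\text{legal}}T_\tau=(h-e_0)+e_{k(x)}$$
for some stage $k(x)$, and $k(x)=2C$ outside $\mathcal D^{+W/4}$. We bound the first term by Lemma 5.1. For the second we use (5.2), except where $k(x)=2C$ and $x\notin\mathcal B'^{+W}$. There $e_{2C}-\bar e$ vanishes unless an island is nearby, in which case Lemma 3.2(5) bounds it by $\lambda^{O(1)}E'/M$.

Apart from $M^{O(1)}$ per unit volume, and the term $-\Gamma$ near fine holes, three kinds of loss remain.

(i) Each unit volume of $\mathcal D^{+W/4}$ loses at most $\lambda^{O(1)}E'$, from $\bar e$ and from illegal moves.

(ii) Each island outside $\mathcal Z$ loses at most $\lambda^{O(1)}(\Theta+E'/M)$, from nearby moves and from $e_{2C}-\bar e$.

(iii) Each unit volume of $\mathcal B'^{+W}$ loses at most $2G'$, counting the first term in the statement.

We charge (i) to points of $\mathcal D$, together with the part of (iii) that comes from bad points within $W/2$ of $\mathcal D$. Each point of a maximal $30R$-separated subset of $\mathcal D$ is then charged at most $\lambda^{O(1)}E'$. It can pay, according to its type:

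- A severe point has gain at least $M^\eta G$ from $h$, or $G_0$ if $n=0$.
- A mark with large innovation has $\gamma_\tau\ge\lambda^{3B}-M^{O(1)}$, and its move is illegal, so this gain has not been used.
- A coarse hole has gain at least $\Gamma'$ from $\bar h$.
- Fine holes, and severe points near them, are covered by the last term in the statement.

Each island in (ii) pays with its gain of at least $G$.

It remains to consider a coarse bad point $x$ farther than $W/2$ from $\mathcal D$. On $B(x,R)$ we have $k=2C$, and $\bar e$ is not subtracted there. Two nearby marks have mismatch at least $E'-1$, so Lemma 3.2(1) gives
$$\int_{B(x,R)}e_{2C}\ge E'/\lambda^{O(1)}-M^{O(1)}.$$
Applied at a maximal $2R$-separated set of such points, this pays for the rest of (iii), provided $B_0$ is large.

The exponents in this last comparison do not involve $B_0$. Once $B_0$ is fixed, the earlier comparisons hold for large $A$ and $B$. ∎

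### 5.5. Resummation

Call a fine polymer *small* if $|S|\le\lambda^2$. Its coarse diameter is then less than 1, and we locate it at its circumcenter. Let $\mathfrak k$ be the measure on the complement of $\mathcal B'^{+W}$ given by
$$\mathfrak k=\mathbb E\big[\mathfrak a-(\text{image of $K$ on small polymers under location})\big].$$
It depends only on $y'$. Insert (5.3) into (5.1), and take the factor $\exp(-\int\bar h-\int d\mathfrak k)$ outside the expectation. We expand what remains in the form (4.1), using the following objects.

- Points $x$, with measure $\mathfrak k-\mathfrak a$, from expanding the exponential. They are supported on $B(x,\ell/2)$.
- Fine polymers, with measure $K$. A small one is supported on the ball of radius $\ell/2$ about its location, and any other on $S^{+\ell/2}$.
- Components $U$, with weight $e^{-Y_U}$, supported on $U^{+\ell/2}$.
- For each component that misses $\mathcal B'$, a *ghost* with the same support and weight $-1$. It comes from writing the factor of that component as $1+(\text{factor}-1)$.

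The function $\Phi$ imposes four conditions. The fine polymers are disjoint. Each component is used at most once, either as itself or as a ghost. The fine bad points in each component used as itself are covered by the fine polymers. Each point of $\mathcal B'$ in the supports lies in a component that is used.

By Lemma 5.3, every fine bad point lies in some component, so this reproduces the covering condition in $\Xi$. Every object is determined by the noise in its support. Thus (4.1) yields a coarse representation, with a measure $K'$ that satisfies (H1).

To bound $K'$, let $n_S$ count seeds, and put
$$Z=\exp\big(\Theta n_S/4+\lambda^{5B}n_H\big).$$
By (3.1) and the bound on the probability of a seed, $\mathbb EZ(\mathcal A)\le e^{2|\mathcal A|}$. Since
$$\operatorname{vol}U\le\operatorname{vol}(U\cap\mathcal B'^{+W})+\lambda^{O(1)}\big(n_S(U)+n_H(U)\big),$$
Lemma 5.4 shows that components and ghosts have weight at most $Z(U)e^{-\sqrt\Theta\operatorname{vol}U}$. After the factors $Z$ are removed, their norm is negligible.

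A fine polymer has coarse size $O(1+|S|/M)$, so by (H2) the polymers that are not small also have negligible norm. The remaining objects have norm at most $\varepsilon$ times a polylogarithmic factor, by (H2) and (H3). When they occur alone, their expectations cancel exactly, by the definition of $\mathfrak k$.

Lemma 4.2 now bounds $\|K'\|_1$ by $\varepsilon^2$ times a polylogarithmic factor. This proves (H2) at the coarse level. The estimate is unaffected if we change $Y_U$ by $O(\operatorname{vol}U)$ for the components that meet $\mathcal B'$.

### 5.6. Contraction

It remains to write $\bar e+\mathfrak k$ in the form $e'+r'$. A *null term* is a function $\int T(x,z)\,dz$, where $T(\cdot,z)$ is supported in $B(z,R)$, has integral zero, and is an equivariant function of the coarse configuration within $2R$ of $z$.

**Lemma 5.5.** *There is a choice of $a',c_1',c_2'$, with*
$$|c_i'-c_i|\le\varepsilon\lambda^{O(1)},\qquad |a'/a-1|\le\varepsilon M^{O(1)}t'/L',$$
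*such that the following holds at distance at least $W+3R$ from $\mathcal B'$. In any chart,*
$$\theta*(\bar e-e'+\mathfrak k)=\mathrm{const}+(\text{null term})+r_0+O\big(\varepsilon\lambda^{O(1)}M^{-1}(1+g)^2\big).$$
*Here $g$ is the largest coarse mismatch within distance $W/2$, and $r_0=O(\varepsilon\lambda^{O(1)})$ depends only on the coarse grid and the chart. The constant, the kernel $T$, and $\nabla_x T$ are at most $\varepsilon$ times a polylogarithmic factor.*

*Proof.* The contributions to $\mathfrak k$ of the small polymers and of the negligible errors fit into the error term. If $n=0$ there is nothing else, and we keep the old parameters. So let $n\ge1$. We must compute $\mathbb E\,r(x)$. Fix a chart $\Lambda_0$, and let $m$ and $H$ be the minimizer and Hessian for the coarse marks.

*The law of the fine marks.* Seeds and fine holes near $x$ have negligible probability, and in their absence the sampler follows the successive predictive laws. Up to a negligible total variation, the fine marks near $x$ therefore have coordinates
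$$A_{x_i,1/M}(m+v)+\text{independent Gaussian noise}.$$
Here $v$ is a centered Gaussian field with covariance $H^{-1}$, independent of the fine grid.

Subtracting a common infinitesimal rigid motion $\xi$ of polylogarithmic size from these coordinates changes the average of $r(x)$ over the grid and the noise only negligibly. To see why, let $\iota=\exp(-t\xi)$. Then $r(x;y)=r(\iota x;\iota y)$ by (H1). The isometry $\iota$ preserves the law of the grid, and it changes the law of the marks in the stated way, up to a negligible total variation. Finally, it moves $x$ negligibly, and $r$ is Lipschitz. We may thus subtract $A_{x,1/M}(m+v)$.

*Taylor expansion.* Fix a fine grid with no holes near $x$, and use fine units for the moment. The coordinates now form a Gaussian vector with mean $\zeta$ and covariance $\Sigma$, where $1\le\Sigma\le\lambda^{O(1)}$. By Korn's inequality, $\zeta$ is a linear function of $Sm$ on the fine ball of radius $3\ell$. Let $\Sigma_0$ be the covariance obtained with $H_0$ in place of $H$. A strain of size 1 in coarse units has size $M^{-d/2}$ in fine units, so Lemma 3.2(5) gives
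$$|\zeta|\le s:=\lambda^{O(1)}M^{-d/2}(1+g)^{1/2},\qquad\|\Sigma-\Sigma_0\|\le\lambda^{O(1)}M^{-d}.$$

Let $\Psi(\zeta,\Sigma)$ be the expectation of $r(x;y)-r(x;\Lambda_0)$. By (H3), this difference is at most $\varepsilon\lambda^{O(1)}(1+|\text{coordinates}|)^4$. Differentiating the Gaussian density shows that the derivatives of $\Psi$ of bounded order are at most $\varepsilon\lambda^{O(1)}(1+|\zeta|)^4$. Hence
$$\Psi(\zeta,\Sigma)=\Psi(0,\Sigma)+D\Psi(0,\Sigma_0)\zeta+\tfrac12D^2\Psi(0,\Sigma_0)\zeta^2+O\big(\varepsilon\lambda^{O(1)}(s^3+s^4)\big),$$
and $\Psi(0,\Sigma)-\Psi(0,\Sigma_0)=O(\varepsilon\lambda^{O(1)}M^{-d})$.

Now average over the fine grid and multiply by $M^d$, to return to coarse units. In the quadratic term we may replace $Sm$ by its value at $x$, since it varies by a relative amount $\lambda^{O(1)}/M$ on the fine ball. Within the error allowed by the lemma,
$$\mathbb E\,r(x)=\Psi_0(x)+r_0(x)+\int\Psi_1(x,w):Sm(x+w)\,dw+\Psi_2(x)[Sm(x)].$$
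Here $\Psi_2(x)$ is a quadratic form, and $\Psi_1(x,\cdot)$ is the representative of the linear term that has least $L^2$ norm on the fine ball. The sizes of $\Psi_0$, $\int|\Psi_1|\,dw$, and $\Psi_2$ are at most $\varepsilon\lambda^{O(1)}$ times $M^{d+1}$, $M^{d/2}$, and $1$, respectively.

*Symmetry.* These three coefficients are equivariant under the symmetries of $\Lambda_0$, and in particular they are periodic in $x$. Since $Sm$ is smooth, convolution with $\theta$ replaces them by their means, with relative error $\lambda^{O(1)}/L'$. This is admissible because $L'\ge M^{2d}$.

Write $\overline\Psi_1$ for the mean of $\Psi_1$. Replacing $Sm(x+w)$ by $Sm(x)$ in the linear term changes it by the divergence of
$$j(x)=\int\!\!\int_0^1 w\;\big(\overline\Psi_1(w):Sm(x+\varsigma w)\big)\,d\varsigma\,dw.$$
After convolution this is the null term with $T(x,z)=\nabla\theta(x-z)\cdot j(z)$, where $j(z)$ is computed from the data and chart at $z$.

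The automorphism group of $\Lambda$ acts irreducibly on traceless symmetric matrices. (These are the irreducible representations of degree 35 of the Weyl group of $E_8$ and of degree 299 of the Conway group [CS].) What remains is therefore the convolution with $\theta$ of
$$\mathrm{const}+b_0\operatorname{tr}Sm+b_1|Sm|^2+b_2(\operatorname{tr}Sm)^2,$$
where $|b_0|\le\varepsilon\lambda^{O(1)}M^{d/2}$ and $|b_1|,|b_2|\le\varepsilon\lambda^{O(1)}$. These numbers depend only on the rule $r$ and the fine parameters.

*New parameters.* Dilate all the lattices by $1+\varrho\,t'/L'$. As in Lemma 3.2(6), up to negligible errors this replaces $m$ by $m-\varrho\,\mathrm{id}$ and leaves the observation terms unchanged. The density thus changes by $-2\varrho\,Q(x;m,\mathrm{id})+O(\varrho^2)$, where $Q$ is polarized. By the same averaging and symmetry, after convolution the first term is a negative constant times $\varrho\operatorname{tr}Sm$. This constant is bounded away from zero, because $Q(x;\mathrm{id})$ is. We choose $\varrho$ to reproduce the term $b_0\operatorname{tr}Sm$.

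Next set $c_i'=c_i+b_i$. To first order, the density changes in three ways. It acquires $b_1|Sm|^2+b_2(\operatorname{tr}Sm)^2$, as desired. Its determinant term changes by $O(\varepsilon\lambda^{O(1)})$, by Lemma 3.2(3), and we add this to $r_0$. Finally, there is the cross term between $m$ and its first variation $\dot m$.

Write $\dot m=\int\dot m_z\,dz$, where $\dot m_z$ is the response to changing the moduli by $b_i\theta(\cdot-z)$. The cross term with $\dot m_z$ decays exponentially away from $z$, and its integral is zero because $m$ is a minimizer. Truncate it to $B(z,R/2)$, convolve with $\theta$, and subtract a negligible multiple of $\theta(\cdot-z)$. The result is the kernel of a null term.

All second-order errors are at most $\varepsilon^2$ times a polylogarithmic factor. ∎

*Completion of the proof of Proposition 4.1.* Set $\bar e-e'$ and $T(\cdot,z)$ equal to zero on $\mathcal B'^{+W}$, and define everywhere
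$$\tilde r=\theta*(\bar e-e'+\mathfrak k)-\mathrm{const}-\int T(\cdot,z)\,dz.$$
Convolution preserves integrals, and the null term integrates to zero. Thus $\int\tilde r$ differs from $\int(\bar e-e'+\mathfrak k)$ by a constant.

Let $r'=\chi\tilde r$, where $\chi$ rises linearly from 0 to 1 as the distance to $\mathcal B'$ goes from $W+3R$ to $W+3R+1$. The remainder $(1-\chi)\tilde r$ is bounded by 1. At each point we add it to the $Y_U$ whose component contains the nearest coarse bad point, as Section 5.5 permits.

For large $A$ we have $\varepsilon\lambda^{O(1)}M^{-1}\ll\varepsilon'$ and $\varepsilon\lambda^{O(1)}\ll\varepsilon'M'$. Lemma 5.5, applied in the same chart to $y'$ and to the constant configuration, therefore gives (H3). The changes in the parameters are summable, so the moduli stay small and $a_n$ converges to a limit $a=1+o(1)$ as $\beta\to\infty$. ∎

## 6. Proof of the main theorem

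Let $X$ be a sample from a translation-invariant Gibbs measure $\nu$. The kernels have finite range, so we can apply them to $X$ in $\mathbb R^d$, with independent noise, and obtain configurations at every level.

**Lemma 6.1.** *At each level, $\mathbb P(0\in\mathcal B^{+W})\le\lambda^{O(1)}/G$.*

*Proof.* Consider a torus of large volume $V$, in the units of that level. By Proposition 4.1, Lemma 3.2(3), and (3.1),
$$\int e^{-\int h}\,|\Xi|\,e^{G\operatorname{vol}(\mathcal B^{+W})}\le e^{\lambda^{O(1)}V},$$
where the outer integral is against the reference measure.

For a lower bound on the partition function, strain the lattice slightly so that it fits on the torus. Take a grid without holes, and take each mark within coordinate distance 1 of the best rigid approximation to the strained lattice at its grid point. At level 0, take one particle within distance $t$ of each site. These configurations have measure at least $e^{-\lambda^{O(1)}V}$. They have no bad points, and $h\le\lambda^{O(1)}$.

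By (H2), the Kotecký–Preiss condition
$$\int\mathbf 1\{S\cap S_0\ne\emptyset\}\,e^{|S|}\,d|K|(S)\le|S_0|$$
holds for every polymer $S_0$. Under this condition the cluster expansion converges and $|\log\Xi|\le\int e^{|S|}d|K|\le V$ [Ue]. We conclude that
$$\log\mathbb E_{\rm torus}\,e^{G\operatorname{vol}(\mathcal B^{+W})}\le\lambda^{O(1)}V.\tag{6.1}$$

Now restrict $\nu$ to a cube of the same size. We claim its relative entropy with respect to the torus measure is $o(V)$. By (2.1), convexity, and $p\ge0$, it is at most $\beta$ times the sum of two expected energies. One is the extra energy due to periodization. The other, which arises from Jensen's inequality for the conditional partition function, is the interaction between the exterior configuration and an independent sample with free boundary conditions. Both are $o(V)$, because $p\ge0$ bounds the $k$-point correlation functions by $(z_0e^{\beta\mu})^k$.

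The entropy inequality and (6.1) now give $G\,\mathbb E_\nu\operatorname{vol}(\mathcal B^{+W})\le\lambda^{O(1)}V+o(V)$, where the volume is taken inside the cube. Divide by $V$ and let $V\to\infty$. ∎

*Proof of Theorem 1.2.* The ergodic components of $\nu$ are Gibbs measures, so we may assume $\nu$ is ergodic. Then $X$ and the noise are jointly ergodic.

Consider the step from level $n$ to level $n+1$. Let $\Omega_n$ be the event that within coarse distance $W$ of the origin there is no fine bad point and no point of $\mathcal D$. By Lemmas 3.1 and 6.1 and the Gaussian tail of the innovations,
$$\mathbb P(\Omega_n^c)\le M^{O(1)}/G\le\lambda_n^{-2}.$$

Let $\Lambda_n$ be the level-$n$ mark nearest the origin. On $\Omega_0$, the proof of Lemma 5.2 shows that $X$ $\beta^{-1/3}$-matches $\Lambda_1$ at 0. On $\Omega_n$ with $n\ge1$, it shows that $\Lambda_n$, $\Lambda_{n+1}$, and the marks nearest to any point of $B(0,L_n)$ at these two levels all agree on that ball to within $\beta_n^{-1/3}$, in physical units.

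By the Borel–Cantelli lemma, $\Lambda_n$ converges almost surely to an isometric copy $\Lambda_X$ of $a\Lambda$. The limit does not depend on the choice of origin, so it is translation equivariant. With probability at least $1-\sum\lambda_n^{-2}$, all the events $\Omega_n$ hold, and then $X$ matches $\Lambda_X$ at 0 to within $\sum\beta_n^{-1/3}$. Both sums tend to zero as $\beta\to\infty$. The ergodic theorem completes the proof. ∎

*Proof of Corollary 1.3.* Take $\delta$ small and $\nu$ ergodic. The lattice $\Lambda_\nu=\Lambda_X-\Lambda_X$ is translation invariant, and hence almost surely constant. Let $\pi(z)$ be the particle nearest to $z$, and for $|k|\le3$ set
$$\zeta_k(X)=\lim_{r\to\infty}\frac1{\operatorname{vol}B(0,r)}\int_{B(0,r)}e^{2\pi i\langle k,\pi(z)\rangle}\,dz.$$
The limit exists almost surely by the ergodic theorem. By Theorem 1.2, it is within $O(\delta)$ of the corresponding average for $\Lambda_X$. That average has modulus 1 if $k$ lies in the dual lattice $\Lambda_\nu^*$, and it vanishes otherwise.

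Since $\Lambda$ is self-dual and generated by its minimal vectors, $\nu$ determines $\Lambda_\nu$. Rotating $\nu$ rotates $\Lambda_\nu$, which proves (1).

For a minimal vector $k\in\Lambda_\nu^*$, the function $\zeta_k$ is nonzero and tail measurable. Translating $X$ by $w$ multiplies it by $e^{2\pi i\langle k,w\rangle}$, so it is not almost surely constant. An extremal Gibbs measure has trivial tail, and would be ergodic if it were translation invariant. This proves (2).

Every automorphism of the Leech lattice has determinant 1 [CS]. Its copies therefore fall into two mirror-image classes, and the functions $|\zeta_k|$ determine the class of $\Lambda_\nu$. Averaging $\nu$ and its mirror image over $SO(24)$ proves (3). ∎

## 7. Generalizations and open questions

The dimensions 8 and 24 enter through Section 2 and through the isotropy of the elastic moduli. We expect the rest of the argument to apply in any dimension $d\ge3$, once the energy has been written as the integral of a nonnegative, rapidly decaying local density with a nondegenerate lattice ground state. We have not checked this, and for the Gaussian in $\mathbb R^3$ no such density is known to us.

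Our proof gives no reasonable value for the temperature at which order sets in, and it says nothing about the nature of the melting transition. It also uses the rapid decay of the Gaussian.

**Open Problem 7.1.** Do inverse power laws crystallize at low temperature in dimensions 8 and 24? Is melting a first-order transition?

For hard spheres the ground states are known, but the vibrations are not close to Gaussian at the scale of the particles, so our induction cannot start there.

**Open Problem 7.2.** Does the hard sphere model in $\mathbb R^8$ or $\mathbb R^{24}$, at large fugacity, satisfy the conclusion of Proposition 4.1 at some large scale?
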